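\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\CB}{CB}

\newcommand{\free}{\mathbb{F}}
\newcommand{\zee}{\mathbb{Z}}
\newcommand{\SL}{SL(2,\mathbb{C})}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\onto}{\twoheadrightarrow}
\newcommand{\gp}[1]{\langle #1\rangle}
\newcommand{\wt}[1]{\widetilde{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Sharp bounds for strict resolutions]{Sharp bounds for strict
  resolutions\\ of limit groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
  Louder showed that a strict resolution from the free group of rank
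  $n$ to the free group of rank $m$ has length at most $3(n-m)$. We
  show that for $n\geq m\geq 2$ the greatest possible length is
  exactly $2(n-m)$. The reason is that the first Betti number minus
  the Euler characteristic drops under every proper strict
  epimorphism of limit groups. The same invariant determines the
  Cantor--Bendixson rank, and the homeomorphism type, of the space of
  marked limit groups. Chains which are not required to be strict
  can be exponentially long.
\end{abstract}

\maketitle

\section{Introduction}

In algebraic geometry over a nonabelian free group $\free$, limit
groups take the place of the coordinate rings of irreducible
varieties. A finitely generated group $L$ is a \emph{limit group} if,
for each finite set $X\subset L\setminus\{1\}$, some homomorphism
$L\to\free$ kills no element of $X$. Equivalently, there is a sequence
$f_j\colon L\to\free$ which \emph{converges to $L$}, meaning that each
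nontrivial element is killed by only finitely many $f_j$. The variety
attached to $L$ is $\Hom(L,\free)$, and its irreducible subvarieties
correspond to the limit group quotients of $L$.

To measure the dimension of such a variety one therefore counts the
steps in a chain of proper (that is, noninjective) epimorphisms of
limit groups. The chains on which Sela's structure
theory~\cite{sela} rests are the strict ones. We take the definition
from~\cite{louder1}, and recall the modular group $\Mod(L)$ in the
next section.

\begin{definition}[Strict]
  An epimorphism $\pi\colon L\onto L'$ of limit groups is
  \emph{strict} if, whenever $f_j\colon L'\to\free$ converges to $L'$,
  one can choose $\phi_j\in\Mod(L)$ so that $f_j\pi\phi_j$ converges
  to $L$. A \emph{strict resolution} is a chain of proper strict
  epimorphisms ending in a free group. The \emph{length} of a chain is
  the number of its arrows.
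\end{definition}

Louder~\cite{louder1} proved that a strict resolution from $\free_n$
to $\free_m$ has length at most $3(n-m)$, the number $3$ being the
dimension of $\SL$. Ould Houcine~\cite{houcine}, also using linearity,
proved that limit groups have finite Cantor--Bendixson rank in the
space of marked limit groups. Louder later bounded the length of an
arbitrary chain of proper epimorphisms of limit groups by a function
of the rank~\cite{louder2,louderGT}. That theorem is qualitative, and
to our knowledge $3(n-m)$ has remained the best estimate for strict
resolutions. We find the exact answer.

\begin{definition}[Complexity]
  The \emph{complexity} of a limit group $L$ is the integer
  \[\kappa(L)=b_1(L)-\chi(L),\]
  where $b_1$ is the first Betti number and $\chi$ is the Euler
  characteristic. For example, $\kappa(\free_n)=2n-1$.
\end{definition}

\begin{theorem}[The length of a strict resolution]
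  \label{main}
  Let $L_0\onto\dotsb\onto L_k$ be a chain of proper strict
  epimorphisms of limit groups. Then
  \[k\leq\kappa(L_0)-\kappa(L_k),\]
  and if $L_0$ is nonabelian then
  $k\leq\kappa(L_0)-3\leq 2b_1(L_0)-4$.

  In particular, a strict resolution from $\free_n$ to $\free_m$ has
  length at most $2(n-m)$. For all $n\geq m\geq 2$ there is one of
  exactly this length.
\end{theorem}

The condition $m\geq2$ is no loss, since a strict quotient of a
nonabelian group is nonabelian. The upper bounds come from the
following statement, in which automorphisms play no part.

\begin{theorem}[Nearby quotients have smaller complexity]
  \label{drop}
  Every limit group $L$ has a finite subset $X\subset L\setminus\{1\}$
  with the following property. If $f\colon L\onto Q$ is a proper
  epimorphism onto a limit group which kills no element of $X$, then
  \[b_1(Q)\leq b_1(L)\quad\text{and}\quad\chi(Q)\geq\chi(L),\]
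  and at least one of the two inequalities is strict.
\end{theorem}

The weak inequalities follow from known results (see
Section~\ref{remarks}). What is new is that they cannot both be
equalities. In Section~\ref{marked} we deduce that $\free_n$, $n\geq2$,
has Cantor--Bendixson rank $2n-4$, and that for $n\geq4$ the space of
$n$--marked limit groups is homeomorphic to the ordinal
$\omega^{2n-4}+1$. In Section~\ref{remarks} we show that without
strictness no linear, or even polynomial, bound is possible.

\section{Splittings and test sets}

We use the following standard facts, for which
see~\cite{sela,bf,cg}. Limit groups are torsion free and finitely
presented. Their finitely generated subgroups, and their finite free
products, are limit groups. Their abelian subgroups are finitely
generated. The centralizer $Z_L(a)$ of a nontrivial element $a$ of a
limit group $L$ is abelian (\emph{commutative transitivity}) and
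malnormal. If $A=Z_L(a)$, then the \emph{extension of a centralizer}
$L*_A(A\times\gp{t})$ is again a limit group. We also need three
theorems.

\begin{itemize}
\item (Kharlampovich--Myasnikov~\cite{km}) Every limit group embeds in
  a group obtained from a finitely generated free group by finitely
  many extensions of centralizers.
\item (M.~Hall~\cite{hall}) Every finitely generated subgroup of
  $\free$ is a free factor of a subgroup of finite index.
\item (Wilton~\cite{wilton}) Every finitely generated subgroup of a
  limit group is \emph{separable}, that is, an intersection of
  subgroups of finite index.
\end{itemize}

From now on $\free$ has rank two. A \emph{splitting} of a group is a
decomposition as a finite graph of groups with finitely generated
vertex groups and finitely generated abelian, possibly trivial, edge
groups. As in~\cite{louder1}, $\Mod(L)<\Aut(L)$ is generated by the
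Dehn twists in one-edged splittings. The only twists we shall need
explicitly come from HNN extensions $L=L'*_E$. They fix $L'$ and send
the stable letter $t$ to $te$, where $e\in Z_{L'}(E)$.

\begin{definition}[Height]
  An abelian limit group has \emph{height} $0$. The height of a
  nonabelian limit group $L$ is $k+1$, where $k$ is least such that
  $L$ embeds in a group obtained from a finitely generated free group
  by $k$ extensions of centralizers.
\end{definition}

The next lemma is well known.

\begin{lemma}
  \label{hierarchy}
  A nonabelian limit group has a splitting whose vertex groups have
  smaller height.
\end{lemma}

\begin{proof}
  Let $L$ have height $k+1$. If $k=0$ then $L$ is free, and we use a
  rose with trivial vertex and edge groups. Otherwise
  $L<G*_A(A\times\gp{t})$, with $G$ obtained by $k-1$ extensions of
  centralizers. Being finitely generated, $L$ acts cocompactly on a
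  subtree of the Bass--Serre tree. The edge stabilizers are abelian,
  hence finitely generated, so the vertex stabilizers are finitely
  generated too. Each of them is abelian or embeds in $G$.
\end{proof}

By induction limit groups have finite classifying spaces. So does any
group $\Gamma$ with a splitting whose vertex groups are limit groups,
and
\begin{equation}
  \label{chi}
  \chi(\Gamma)=\sum_v\chi(\Gamma_v)-\sum_e\chi(\Gamma_e).
\end{equation}
Here an edge group contributes $\chi(\Gamma_e)=1$ if it is trivial and
$\chi(\Gamma_e)=0$ otherwise.

\begin{definition}[Test set]
  \emph{Test sets} for a limit group $L$ are defined by induction on
  height. If $L$ is trivial, the test set is empty. If $L$ is
  nontrivial and abelian, a test set consists of one nontrivial
  element. If $L$ is nonabelian, choose a splitting as in
  Lemma~\ref{hierarchy} and take the union of test sets for its vertex
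  groups and its edge groups.
\end{definition}

Thus a test set is a finite subset of $L\setminus\{1\}$, and it meets
every nontrivial edge group of the chosen splitting. The empty set is
a test set for $\free_n$ when $n\geq2$.

\section{Counting cocycles}

We shall read off the Euler characteristic from cohomology with
twisted coefficients. Let $W$ be a finite dimensional complex
representation of a finitely generated group $G$, and put
\[\delta(G;W)=\dim H^0(G;W)-\dim H^1(G;W).\]
A cocycle $z\in Z^1(G;W)$ defines an affine action
$g\cdot w=gw+z(g)$. Cohomologous cocycles give actions which are
conjugate by a translation, and $z$ is a coboundary exactly when the
action has a fixed point.

Suppose $G$ is abelian and contains an element which does not have $1$
as an eigenvalue on $W$. In each of these affine actions that element
has a unique fixed point, which is then the unique fixed point of
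$G$. Hence $H^0(G;W)=H^1(G;W)=0$.

\begin{lemma}
  \label{mv}
  Let $\Gamma$ have a splitting, and let $W$ be a finite dimensional
  representation of $\Gamma$. Suppose every nontrivial edge group
  contains an element without eigenvalue $1$. Then restriction
  $H^1(\Gamma;W)\to\bigoplus_vH^1(\Gamma_v;W)$ is onto, and
  \[\delta(\Gamma;W)=\sum_v\delta(\Gamma_v;W)-\sum_e\delta(\Gamma_e;W).\]
\end{lemma}

\begin{proof}
  All the groups $H^1(\Gamma_e;W)$ vanish. The Mayer--Vietoris
  sequence of a graph of groups~\cite[VII.9]{brown}, with coefficients
  in $W$, therefore begins
  \[0\to H^0(\Gamma)\to\bigoplus_vH^0(\Gamma_v)\to
    \bigoplus_eH^0(\Gamma_e)\to H^1(\Gamma)\to
    \bigoplus_vH^1(\Gamma_v)\to0.\qedhere\]
\end{proof}

\begin{lemma}
  \label{count}
  Let $L$ be a limit group with test set $S$. If no element of $S$ has
  eigenvalue $1$ on $W$, then $\delta(L;W)=\chi(L)\dim W$.
\end{lemma}

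\begin{proof}
  Both sides equal $\dim W$ if $L$ is trivial, and both vanish if $L$
  is nontrivial and abelian. The general case follows by induction on
  height from Lemma~\ref{mv} and~\eqref{chi}.
\end{proof}

Fix an embedding of $\free$ in $\SL$ as a Schottky group, so that no
nontrivial element has an eigenvalue of modulus one. Let
$V=\mathbb{C}^2$ be the resulting representation. A homomorphism
$\rho\colon\Gamma\to\free$ makes $V$ a representation of $\Gamma$ and
of its subgroups.

\begin{lemma}
  \label{covers}
  Let $\Gamma$ have a splitting whose vertex groups are limit groups,
  and let $S$ be a union of test sets for its vertex and edge
  groups. If $\rho\colon\Gamma\to\free$ kills no element of $S$, then
  $\delta(\Gamma_0;V)=2\chi(\Gamma_0)$ for every subgroup
  $\Gamma_0<\Gamma$ of finite index.
\end{lemma}

The splitting may be a single vertex, so the lemma applies to a limit
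group with a test set.

\begin{proof}
  Let $W=V\otimes\mathbb{C}[\Gamma/\Gamma_0]$. By Shapiro's lemma
  $\delta(\Gamma_0;V)=\delta(\Gamma;W)$. An eigenvalue of $s\in S$ on
  $W$ is an eigenvalue of $\rho(s)$ times a root of unity, so it is
  not $1$. Lemmas~\ref{mv} and~\ref{count} and~\eqref{chi} give
  \[\delta(\Gamma;W)=\chi(\Gamma)\dim W
    =2[\Gamma:\Gamma_0]\chi(\Gamma)=2\chi(\Gamma_0).\qedhere\]
\end{proof}

\section{Cocycles which see the kernel}

We first treat quotients in which the vertex groups of a splitting
embed. The kernel is then the fundamental group of a graph. A circle
in this graph gives either a cocycle which is nonzero on the kernel,
and so a change in Euler characteristic, or an element of the kernel
which centralizes an edge group.

\begin{proposition}
  \label{onestep}
  Let $\Gamma$ have a splitting $\Delta$, and let
  $\pi\colon\Gamma\onto Q$ be an epimorphism onto a limit group which
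  is injective on each vertex group. Then $\chi(\Gamma)\leq\chi(Q)$.

  Suppose moreover that $\chi(\Gamma)=\chi(Q)$, that $\Gamma$ is a
  limit group, and that $\pi$ is proper. Then some nontrivial element
  of $\Ker\pi$ centralizes a nontrivial edge group of $\Delta$.
\end{proposition}

\begin{proof}
  The vertex and edge groups of $\Delta$ embed in $Q$, so they are
  limit groups. Let $S\subset Q\setminus\{1\}$ consist of a test set
  for $Q$ and the images of test sets for all these groups. Call
  $\rho\colon Q\to\free$ \emph{admissible} if it kills no element of
  $S$. Admissible maps exist because $Q$ is a limit group.

  Let $\rho$ be admissible, let $Q_0<Q$ have finite index, and put
  $\Gamma_0=\pi^{-1}(Q_0)$. These groups act on $V$ through $\rho$ and
  $\rho\pi$. Since $\Gamma_0\to Q_0$ is onto,
  $H^0(Q_0;V)=H^0(\Gamma_0;V)$ and
  $\pi^*\colon H^1(Q_0;V)\to H^1(\Gamma_0;V)$ is injective. By
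  Lemma~\ref{covers} the cokernel of $\pi^*$ has dimension
  \[\delta(Q_0;V)-\delta(\Gamma_0;V)
    =2[Q:Q_0]\bigl(\chi(Q)-\chi(\Gamma)\bigr).\]
  This proves the first assertion.

  Now assume the additional hypotheses, and let $N=\Ker\pi$. Then
  $\pi^*$ is onto. Coboundaries vanish on $N$, since $N$ acts
  trivially on $V$. Therefore:
  \begin{equation}
    \label{descend}
    \parbox{0.8\textwidth}{For every admissible $\rho$ and every
      $Q_0$ of finite index, each cocycle $\Gamma_0\to V$ vanishes on
      $N$, and so descends to $Q_0$.}
  \end{equation}

  Let $T$ be the Bass--Serre tree of $\Delta$. The group $N$ acts
  freely on $T$, and $Q$ acts on the graph $Y=N\backslash T$. If $x$
  is a cell (a vertex or an edge) of $T$ with image $y$ in $Y$, then
  $\pi$ maps the stabilizer $\Gamma_x$ isomorphically onto $Q_y$.

  Since $N\neq1$, the graph $Y$ contains an embedded circle $C$. Let
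  its vertices be $y_1,\dotsc,y_r$ and its edges $e_1,\dotsc,e_r$,
  where $r\geq1$, indices are read modulo $r$, and $e_j$ runs from
  $y_j$ to $y_{j+1}$. Lift $C$ to a line in $T$, with vertices $x_j$
  and edges $\wt e_j$, $j\in\zee$. There is a nontrivial $u\in N$ with
  $ux_j=x_{j+r}$ and $u\wt e_j=\wt e_{j+r}$ for all $j$.

  Suppose $y$ and $qy$ are distinct cells of $C$, with $q\in Q$. Then
  $q\notin Q_y$, and $Q_y$ is finitely generated. By Wilton's theorem
  there is a normal subgroup $K<Q$ of finite index with
  $q\notin KQ_y$, that is, with $qy\notin Ky$. Intersecting finitely
  many such subgroups, we obtain $Q_1<Q$ of finite index such that
  distinct cells of $C$ lie in distinct $Q_1$--orbits. Consequently,
  whenever $Q_0<Q_1$, the cells
  $x_1,\dotsc,x_r,\wt e_1,\dotsc,\wt e_r$ lie in distinct
  $\Gamma_0$--orbits.

  \smallskip
  \emph{Step 1: every edge of $C$ has nontrivial stabilizer.} If not,
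  shift the indices so that $\Gamma_{\wt e_1}=1$. Take any admissible
  $\rho$, let $Q_0=Q_1$, and choose $w\in V\setminus\{0\}$. Define a
  $V$--valued $1$--cochain $c$ on $T$ by $c(\gamma\wt e_1)=\gamma w$
  for $\gamma\in\Gamma_0$, and by $c=0$ on edges outside this orbit.
  It is well defined and $\Gamma_0$--equivariant. Let $z(\gamma)$ be
  the sum of $c$ along the oriented segment $[x_1,\gamma x_1]$. Then
  $z$ is a cocycle on $\Gamma_0$. The segment $[x_1,ux_1]$ consists of
  $\wt e_1,\dotsc,\wt e_r$, and only the first of these lies in the
  support of $c$. Thus $z(u)=w\neq0$, contrary to~\eqref{descend}.

  \smallskip
  \emph{Step 2: $Q_{e_j}$ commutes with $Q_{e_{j+1}}$ for every $j$.}
  If not, then $r\geq2$, and after shifting the indices there are
  $a\in Q_{e_r}$ and $b\in Q_{e_1}$ which do not commute. Both fix
  $y_1$. Choose an admissible $\rho$ which does not kill $[a,b]$. Then
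  $\rho(a)$ and $\rho(b)$ freely generate a subgroup of $\free$, so by
  Hall's theorem they belong to a basis of a subgroup $F<\free$ of
  finite index. A cocycle on a free group can be prescribed
  arbitrarily on a basis. Hence there is $\zeta\in Z^1(F;V)$ with
  \[\zeta(\rho(a))=0\quad\text{and}\quad\zeta(\rho(b))\neq0.\]
  In the affine action defined by $\zeta$, the element $\rho(a)$ fixes
  $0$ and $\rho(b)$ does not. Every nontrivial element of $F$ has
  exactly one fixed point, which it shares with its nontrivial
  powers. So for $m\geq1$ the elements $\rho(a)^m$ and $\rho(b)^m$
  have no common fixed point.

  Let $Q_0=Q_1\cap\rho^{-1}(F)$. The action on $T$ gives a splitting
  of $\Gamma_0$. Each nontrivial edge stabilizer in $\Gamma_0$
  contains an element whose image in $Q$ is a positive power of a
  conjugate of an element of $S$. Such an element has no eigenvalue
  $1$ on $V$, so Lemma~\ref{mv} applies. As $x_1,\dotsc,x_r$ lie in
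  distinct orbits, there is $z\in Z^1(\Gamma_0;V)$ such that
  \begin{itemize}
  \item on $\Gamma_0\cap\Gamma_{x_1}$, $z$ is cohomologous to
    $\zeta\rho\pi$;
  \item on $\Gamma_0\cap\Gamma_{x_j}$, $2\leq j\leq r$, $z$ is a
    coboundary.
  \end{itemize}
  By~\eqref{descend}, $z$ defines an affine action of $Q_0$ on $V$. By
  Step~1 each of the abelian groups $Q_0\cap Q_{e_j}$ is nontrivial,
  so it contains an element without eigenvalue $1$ and has a unique
  fixed point $p_j$. For $2\leq j\leq r$ the group $Q_0\cap Q_{y_j}$
  has a fixed point, and it contains both $Q_0\cap Q_{e_{j-1}}$ and
  $Q_0\cap Q_{e_j}$. Therefore $p_{j-1}=p_j$, and so $p_1=p_r$.

  Choose $m\geq1$ with $a^m,b^m\in Q_0$. These two elements of
  $Q_0\cap Q_{y_1}$ both fix $p_1=p_r$. But the action of
  $Q_0\cap Q_{y_1}$ is conjugate by a translation to the one defined
  by $\zeta\rho$, in which they have no common fixed point. This
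  contradiction completes Step~2.

  \smallskip
  The groups $\Gamma_{\wt e_j}$ and $\Gamma_{\wt e_{j+1}}$ lie in
  $\Gamma_{x_{j+1}}$, on which $\pi$ is injective. By Steps~1 and~2
  they are nontrivial and commute. Commutative transitivity in
  $\Gamma$ now puts all the $\Gamma_{\wt e_j}$ in a single maximal
  abelian subgroup $A$. In particular $A$ contains $\Gamma_{\wt e_1}$
  and $u\Gamma_{\wt e_1}u^{-1}$, so $u\in A$ by malnormality. Thus $u$
  centralizes $\Gamma_{\wt e_1}$, and a conjugate of $u$ centralizes a
  nontrivial edge group of $\Delta$.
\end{proof}

For a general quotient the vertex groups need not embed. We deal with
this by replacing them with their images.

\begin{theorem}
  \label{euler}
  Let $L$ be a limit group with test set $S$, and let
  $f\colon L\onto Q$ be an epimorphism onto a limit group which kills
  no element of $S$. Then $\chi(L)\leq\chi(Q)$. If equality holds and
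  $f$ is injective on $Z_L(s)$ for each $s\in S$, then $f$ is an
  isomorphism.
\end{theorem}

\begin{proof}
  We induct on the height of $L$. The trivial group needs no
  comment. If $L$ is nontrivial and abelian then so is $Q$, both Euler
  characteristics vanish, and $L=Z_L(s)$ for the element $s$ of $S$.

  Otherwise consider the splitting of $L$ used to define $S$. Let
  $\Gamma$ be the quotient of $L$ by the normal closure of the groups
  $L_v\cap\Ker f$. Since $\Ker f$ is normal, each edge group $L_e$
  meets the adjacent groups $L_v\cap\Ker f$ in the same subgroup,
  $L_e\cap\Ker f$. So $\Gamma$ has a splitting over the same graph,
  with vertex groups $f(L_v)$ and edge groups $f(L_e)$. The induced
  map $\Gamma\onto Q$ is injective on vertex groups.

  Every nontrivial $L_e$ meets $S$, so $\chi(f(L_e))=\chi(L_e)$ for
  all $e$. By induction $\chi(L_v)\leq\chi(f(L_v))$ for all $v$.
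  Hence~\eqref{chi} and Proposition~\ref{onestep} give
  \[\chi(L)\leq\chi(\Gamma)\leq\chi(Q).\]

  Suppose that $\chi(L)=\chi(Q)$ and that $f$ is injective on each
  $Z_L(s)$. Then $\chi(L_v)=\chi(f(L_v))$ for all $v$, and by
  induction $f$ is injective on every $L_v$. Thus $\Gamma=L$, which is
  a limit group. If $f$ were proper, Proposition~\ref{onestep} would
  give a nontrivial element of $\Ker f$ centralizing a nontrivial edge
  group, and hence an element of $S$. This is contrary to hypothesis.
\end{proof}

\section{Application to strict resolutions}

Theorem~\ref{euler} leaves one way for a quotient to be proper without
changing $\chi$: it may kill part of a centralizer. We show that the
first Betti number detects this. The next two lemmas are standard.

\begin{lemma}
  \label{elliptic}
  Let $G'=G*_A(A\times\gp{t})$ be an extension of a centralizer of a
  limit group $G$. Every noncyclic abelian subgroup $B<G'$ is
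  conjugate into $G$ or into $A\times\gp{t}$.
\end{lemma}

\begin{proof}
  Consider the action of $B$ on the Bass--Serre tree. If its edge
  stabilizers are trivial then $B$, being finitely generated,
  noncyclic and freely indecomposable, fixes a vertex. Otherwise we
  may conjugate so that $B\cap A\neq1$, and then $B$ commutes with $t$
  by commutative transitivity. Edge stabilizers die under the map
  $G'\to\zee$ which kills $G$ and sends $t$ to $1$. So $t$ fixes
  exactly one vertex, and $B$ fixes it too.
\end{proof}

\begin{lemma}
  \label{homology}
  An abelian subgroup $B$ of a limit group $L$ which has trivial image
  in $H_1(L;\mathbb{R})$ is cyclic.
\end{lemma}

\begin{proof}
  We may replace $L$ by a group containing it, so assume that $L$ is
  obtained from a free group by $k$ extensions of centralizers. The
  case $k=0$ is clear. Let $L=G*_A(A\times\gp{t})$ and suppose $B$ is
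  noncyclic. All elements of $B$ have exponent sum zero in $t$, so by
  Lemma~\ref{elliptic} we may conjugate $B$ into $G$. The retraction
  $L\to G$ which kills $t$ shows that $B$ has trivial image in
  $H_1(G;\mathbb{R})$. By induction $B$ is cyclic, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{drop}]
  Let $S$ be a test set for $L$, and let $K$ be the kernel of
  $L\to H_1(L;\mathbb{R})$. By Lemma~\ref{homology} the group
  $Z_L(s)\cap K$ is cyclic for each $s\in S$. Let $X$ consist of $S$
  and a generator of each of these groups which is nontrivial.

  Suppose $f\colon L\onto Q$ kills no element of $X$. Then
  $b_1(Q)\leq b_1(L)$ because $f$ is onto, and $\chi(Q)\geq\chi(L)$ by
  Theorem~\ref{euler}. Assume that both are equalities. Then $f$ is an
  isomorphism on $H_1(-;\mathbb{R})$, so $\Ker f<K$. Since $Q$ is
  torsion free, $f$ is injective on each $Z_L(s)\cap K$, and hence on
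  each $Z_L(s)$. By Theorem~\ref{euler}, $f$ is not proper.
\end{proof}

Note that for $L=\free_n$, $n\geq2$, the proof allows $X=\emptyset$.

\begin{lemma}
  \label{range}
  If $L$ is a nonabelian limit group then
  $3\leq\kappa(L)\leq 2b_1(L)-1$.
\end{lemma}

\begin{proof}
  Let $S$ be a test set, and choose $\rho\colon L\to\free$ with
  nonabelian image which kills no element of $S$. The image is free of
  rank at least two. So $b_1(L)\geq2$, and $\chi(L)\leq-1$ by
  Theorem~\ref{euler}. This is the lower bound.

  For $\sigma$ in the irreducible variety $\Hom(\free,\SL)=\SL^2$, let
  $V_\sigma$ be $\mathbb{C}^2$ with $L$ acting through $\sigma\rho$,
  and put
  \[d(\sigma)=\dim Z^1(L;V_\sigma)=2-\delta(L;V_\sigma).\]
  A finite presentation of $L$ expresses $d(\sigma)$ as the nullity of
  a matrix whose entries are polynomial in $\sigma$. So
  $d(\sigma)\leq2b_1(L)$ on a Zariski open set, which contains the
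  trivial representation. The condition that no element of $S$ has
  eigenvalue $1$ is also Zariski open. It holds for a Schottky
  embedding, and by Lemma~\ref{count} it implies
  $d(\sigma)=2-2\chi(L)$. The two open sets meet, so
  $1-\chi(L)\leq b_1(L)$. This is the upper bound.
\end{proof}

\begin{lemma}
  \label{criterion}
  An epimorphism $\pi\colon L\onto L'$ of limit groups is strict if
  and only if, for every finite $X\subset L\setminus\{1\}$, there is
  $\phi\in\Mod(L)$ such that $\pi\phi$ kills no element of $X$.
\end{lemma}

\begin{proof}
  Necessity follows by applying the definition to any sequence
  converging to $L'$. For sufficiency, exhaust $L\setminus\{1\}$ by
  finite sets $X_1\subset X_2\subset\dotsb$, with corresponding
  automorphisms $\psi_i$. If $f_j$ converges to $L'$, choose
  $j_1<j_2<\dotsb$ so that $f_j$ kills no element of $\pi\psi_i(X_i)$
  for $j\geq j_i$. Put $\phi_j=\psi_i$ for $j_i\leq j<j_{i+1}$.
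\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
  Let $\pi\colon L\onto L'$ be proper and strict, and let $X$ be given
  by Theorem~\ref{drop}. By Lemma~\ref{criterion} some $\pi\phi$ kills
  no element of $X$. It is a proper epimorphism, so
  $\kappa(L')\leq\kappa(L)-1$. Applying Lemma~\ref{criterion} to a
  nontrivial commutator shows that $L'$ is nonabelian if $L$ is. All
  the upper bounds now follow from Lemma~\ref{range} and the equality
  $\kappa(\free_n)-\kappa(\free_m)=2(n-m)$.

  For sharpness it suffices to go from $\free_{r+1}$ to $\free_r$ in
  two steps whenever $r\geq2$. Let $x_1,\dotsc,x_r$ be a basis of
  $\free_r$, and consider the proper epimorphisms
  \[\free_r*\gp{t}\xrightarrow{\ \alpha\ }
    M=\gp{x_1,\dotsc,x_r,t\mid[x_1,t]}\xrightarrow{\ \beta\ }\free_r,\]
  where $\beta$ kills $t$. We check that they are strict, using
  Lemma~\ref{criterion}.

  The group $M$ is an HNN extension of $\free_r$ over $\gp{x_1}$. Let
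  $\phi_j$ be the twist $t\mapsto tx_1^j$. Also
  $M=\gp{x_1,t}*\gp{x_2,\dotsc,x_r}$. The map $\beta\phi_j$ is the
  identity on the second factor, and sends a nontrivial element
  $x_1^pt^q$ of the first to $x_1^{p+jq}$, which is nontrivial for
  large $j$. By the normal form in a free product, a given nontrivial
  element of $M$ survives $\beta\phi_j$ for large $j$. So $\beta$ is
  strict.

  View $\free_r*\gp{t}$ as an HNN extension over the trivial group,
  and let $\psi_j$ be the twist $t\mapsto tx_1^jx_2x_1^{-j}$. The map
  $\beta\alpha\psi_j$ is the identity on $\free_r$. Any other element
  has the form $g_0t^{n_1}g_1\dotsm t^{n_l}g_l$, with $l\geq1$, all
  $n_i\neq0$, all $g_i\in\free_r$, and $g_i\neq1$ for $0<i<l$. Its
  image is
  \[(g_0x_1^j)\,x_2^{n_1}\,(x_1^{-j}g_1x_1^j)\,x_2^{n_2}\dotsm
    x_2^{n_l}\,(x_1^{-j}g_l).\]
  For large $j$ each bracket reduces to a nonempty word, whose letters
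  adjacent to the displayed powers of $x_2$ are $x_1^{\pm1}$. No
  further cancellation occurs, so the element survives
  $\beta\alpha\psi_j$, and therefore $\alpha\psi_j$. So $\alpha$ is
  strict.
\end{proof}

\section{The space of marked limit groups}
\label{marked}

For a limit group $L$, let $\LL(L)$ be the set of normal subgroups $N$
such that $L/N$ is a limit group, with the topology induced from
$\{0,1\}^L$. The space $\LL_n=\LL(\free_n)$ of \emph{$n$--marked limit
groups} is compact and metrizable~\cite{cg}, and it is countable by
finite presentability. An epimorphism $L\onto L'$ identifies $\LL(L')$
with an open subset of $\LL(L)$, because its kernel is the normal
closure of a finite set. Hence the Cantor--Bendixson rank of a marked
limit group does not depend on the marking. It is the rank $\CB(L)$ of
the point $\{1\}\in\LL(L)$. Our convention is that isolated points
have rank $0$.

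Ould Houcine~\cite{houcine} showed that $\CB(L)$ is finite, that
$\CB(\zee^r)=r-1$ for $r\geq1$, and that $\CB(\free_n)\geq n-2$. (His
rank is one more than ours.) The trivial group is isolated.

\begin{theorem}
  \label{cb}
  If $L$ is a nonabelian limit group then
  $\CB(L)\leq\kappa(L)-3\leq2b_1(L)-4$. For $n\geq2$ we have
  $\CB(\free_n)=2n-4$. The space $\LL_n$ is homeomorphic to the
  ordinal
  \[\omega+1\ \ (n=2),\qquad\omega^2\cdot2+1\ \ (n=3),\qquad
    \omega^{2n-4}+1\ \ (n\geq4).\]
\end{theorem}

\begin{proof}
  Add a nontrivial commutator to the set $X$ of
  Theorem~\ref{drop}. The subgroups disjoint from $X$ form a
  neighborhood of $\{1\}$ in $\LL(L)$. Every other point of this
  neighborhood has a nonabelian quotient of complexity less than
  $\kappa(L)$. By Lemma~\ref{range} there are no such points if
  $\kappa(L)=3$, and in general $\CB(L)\leq\kappa(L)-3$ by induction.

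  If $\pi\colon L\onto L'$ is proper and strict then, by
  Lemma~\ref{criterion}, $\{1\}$ is a limit of nontrivial subgroups
  $\Ker(\pi\phi_j)$, each of rank $\CB(L')$. So $\CB(L)>\CB(L')$. The
  strict resolution of length $2n-4$ from $\free_n$ to $\free_2$ now
  gives $\CB(\free_n)\geq2n-4$, and equality follows.

  Theorem~\ref{drop} holds for $\free_n$ with $X=\emptyset$. So every
  nonabelian point of $\LL_n$ other than $\free_n$ has complexity at
  most $2n-2$, and rank at most $2n-5$. Among the abelian points,
  $\zee^n$ has rank $n-1$ and the others have smaller rank. The points
  of greatest rank are therefore $\zee^2$, of rank $1$, when $n=2$;
  $\zee^3$ and $\free_3$, of rank $2$, when $n=3$; and $\free_n$, of
  rank $2n-4$, when $n\geq4$. By the theorem of Mazurkiewicz and
  Sierpi\'nski~\cite{ms}, a countable compact metrizable space with
  exactly $p$ points of greatest rank $d\geq1$ is homeomorphic to
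  $\omega^d\cdot p+1$.
\end{proof}

\section{Remarks}
\label{remarks}

Strictness cannot be omitted from Theorem~\ref{main}. The following
construction shows that the bound $D(n)$ in Louder's theorem on Krull
dimension~\cite[Theorem~1.1]{louderGT} must grow at least
exponentially. It is elementary, but we know of no reference for it.

\begin{proposition}
  For $n\geq2$ there is a chain of $2^{n-1}$ proper epimorphisms of
  limit groups beginning with $\free_n$.
\end{proposition}

\begin{proof}
  Call an epimorphism \emph{good} if its domain is nonabelian and its
  kernel contains an element with cyclic centralizer. A good
  epimorphism is proper. We construct a chain of $2^{n-1}-1$ good
  epimorphisms from $\free_n$ to $\zee$, after which we append
  $\zee\onto1$. For $n=2$ take $\free_2\onto\zee$.

  Let $f\colon L\onto L'$ be a good epimorphism of limit groups, and
  let $c\in\Ker f$ have cyclic centralizer $A$. Since $L'$ is torsion
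  free, $A<\Ker f$. So there are epimorphisms of limit groups
  \[L*\gp{t}\onto L*_A(A\times\gp{t})\onto L'*\gp{t}.\]
  The first kills $[c,t]$, which is hyperbolic in the free product and
  so has cyclic centralizer. For the second, choose
  $g\in L\setminus A$ and put $c'=gcg^{-1}$. By malnormality
  $c'\notin A$. The element $c'tc't^{-1}$ lies in the kernel and is
  hyperbolic in the amalgam, so its centralizer is cyclic by
  Lemma~\ref{elliptic}. Thus both maps are good.

  Applied to each arrow of a good chain of length $k$ from $\free_n$
  to $\zee$, this gives a good chain of length $2k$ from $\free_{n+1}$
  to $\free_2$. Follow it by $\free_2\onto\zee$ to obtain length
  $2k+1$.
\end{proof}

We do not obtain an explicit upper bound for $D(n)$.

In~\cite{louder1} the height of the abelian analysis lattice of a
limit group is bounded by the length of a strict resolution, and so by
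three times the rank. Theorem~\ref{main} can be substituted in that
argument, and it replaces three times the rank by twice the first
Betti number.

Finally we record what the method owes to earlier work. The plan of
finding an integer which drops along strict maps is Louder's, his
integer being the dimension of a subvariety of $\Hom(L,\SL)$.
Kochloukova~\cite{kochloukova} proved that nonabelian limit groups
have negative Euler characteristic. Bridson and Kochloukova~\cite{bk}
showed that the first $\ell^2$--Betti number of a nontrivial limit
group is $-\chi$. Together with Pichot's upper semicontinuity
theorem~\cite{pichot}, this already gives $\chi(Q)\geq\chi(L)$ for
quotients $Q$ close enough to $L$, though not the analysis of
equality. Lemma~\ref{count} is a finite dimensional counterpart of
their computation. The idea of proving that a map is injective by
comparing dimensions of spaces of cocycles was suggested by
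Jaikin-Zapirain's use of torsion free modules over group
algebras~\cite{jaikin}. Passing to a finite cover to prescribe
cocycles on a subgroup is related to the $L^2$--Hall property
of~\cite{aj}; see also~\cite{fm}. None of the results of the papers
cited in this paragraph is used in our proofs.

\begin{thebibliography}{99}

\bibitem{aj} Y.~Antol\'in and A.~Jaikin-Zapirain, \emph{The Hanna
  Neumann conjecture for surface groups}, Compos. Math. \textbf{158}
  (2022).

\bibitem{bf} M.~Bestvina and M.~Feighn, \emph{Notes on Sela's work:
  limit groups and Makanin--Razborov diagrams}, Geometric and
  cohomological methods in group theory, London Math. Soc. Lecture
  Note Ser. \textbf{358}, Cambridge Univ. Press, 2009.

\bibitem{bk} M.~R. Bridson and D.~H. Kochloukova, \emph{Volume
  gradients and homology in towers of residually-free groups},
  Math. Ann. \textbf{367} (2017).

\bibitem{brown} K.~S. Brown, \emph{Cohomology of groups}, Graduate
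  Texts in Mathematics \textbf{87}, Springer, 1982.

\bibitem{cg} C.~Champetier and V.~Guirardel, \emph{Limit groups as
  limits of free groups}, Israel J. Math. \textbf{146} (2005), 1--75.

\bibitem{fm} S.~P. Fisher and I.~Morales, \emph{The Hanna Neumann
  conjecture for graphs of free groups with cyclic edge groups},
  arXiv:2311.12910.

\bibitem{hall} M.~Hall, Jr., \emph{Coset representations in free
  groups}, Trans. Amer. Math. Soc. \textbf{67} (1949), 421--432.

\bibitem{jaikin} A.~Jaikin-Zapirain, \emph{Free $\mathbb{Q}$-groups
  are residually torsion-free nilpotent}, Ann. Sci. \'Ec. Norm.
  Sup\'er. \textbf{57} (2024).

\bibitem{km} O.~Kharlampovich and A.~Myasnikov, \emph{Irreducible
  affine varieties over a free group. II}, J. Algebra \textbf{200}
  (1998), 517--570.

\bibitem{kochloukova} D.~H. Kochloukova, \emph{On subdirect products
  of type $FP_m$ of limit groups}, J. Group Theory \textbf{13} (2010),
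  1--19.

\bibitem{louder1} L.~Louder, \emph{Krull dimension for limit groups I:
  Bounding strict resolutions}, arXiv:math/0702115.

\bibitem{louder2} L.~Louder, \emph{Krull dimension for limit groups
  II: Aligning JSJ decompositions}, arXiv:0805.1935.

\bibitem{louderGT} L.~Louder, \emph{Krull dimension for limit groups},
  Geom. Topol. \textbf{16} (2012), 219--299.

\bibitem{ms} S.~Mazurkiewicz and W.~Sierpi\'nski, \emph{Contribution
  \`a la topologie des ensembles d\'enombrables}, Fund. Math.
  \textbf{1} (1920), 17--27.

\bibitem{houcine} A.~Ould Houcine, \emph{Note on the Cantor--Bendixson
  rank of limit groups}, arXiv:0804.2841.

\bibitem{pichot} M.~Pichot, \emph{Semi-continuity of the first
  $\ell^2$-Betti number on the space of finitely generated groups},
  Comment. Math. Helv. \textbf{81} (2006), 643--652.

\bibitem{sela} Z.~Sela, \emph{Diophantine geometry over groups. I.
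  Makanin--Razborov diagrams}, Publ. Math. Inst. Hautes \'Etudes Sci.
  \textbf{93} (2001), 31--105.

\bibitem{wilton} H.~Wilton, \emph{Hall's theorem for limit groups},
  Geom. Funct. Anal. \textbf{18} (2008), 271--303.

\end{thebibliography}

\end{document}
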